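\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{sect}{}[section]
\newtheorem{subsect}{}[sect]
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\w}{\mathbf{w}}

\begin{document}

\title{A Finite State Sum that Detects Exotic\\ Oriented 4-Manifolds with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Crane and Frenkel hoped to obtain invariants of Donaldson--Floer type from state sums on triangulated $4$-manifolds. The state sums constructed since then have not separated any orientable exotic pair.

In this paper we construct a state sum with finitely many states and with weights in $\F_2$, defined on triangulations of bounded valence with prescribed boundary. Its partition function is independent of the triangulation. It equals the Heegaard Floer cobordism invariant whenever the first cohomology mod $2$ vanishes. It distinguishes homeomorphic simply connected $4$-manifolds and detects Akbulut's cork. Each weight depends on the labels in a ball of fixed radius. We also prove, over any field, that a state sum invariant with weights on single simplices depends only on the stable diffeomorphism type.
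\end{abstract}

\tableofcontents

\section{Introduction}

The $3$-manifold invariants of Turaev--Viro \cite{TV} and Dijkgraaf--Witten \cite{DW} are finite sums of products of local weights on a triangulation. Crane and Frenkel \cite{CF} proposed that such sums in dimension $4$ might reach the invariants of Donaldson and Floer, and so distinguish smooth structures. The work closest to ours is the following.

Carter, Kauffman, and Saito \cite{CKS} carried out the Crane--Frenkel construction for cocycles of a finite group, and asked whether the result has a connection with Donaldson theory. Other state sums come from ribbon categories \cite{CKY} and fusion $2$-categories \cite{DR}. On the other hand, unitary field theories cannot separate smoothly $s$-cobordant $4$-manifolds \cite{FK}, and Reutter \cite{R} showed that semisimple theories cannot separate stably diffeomorphic ones. H\"ohn \cite{H} recently distinguished a nonorientable exotic pair by a state sum. That pair is not stably diffeomorphic; see also \cite{RS}. Ren and Willis \cite{RW} detected orientable exotic manifolds with boundary by skein lasagna modules, which are not finite sums on a triangulation. As far as we know, no finite state sum has separated an orientable exotic pair, or any two stably diffeomorphic manifolds.

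In this paper we construct a state sum that does both. Fix a triangulated $3$-manifold $Y$, a class $c\in\HF(Y)$, and a bound on the valence of vertices. We define a finite set of labels and a finite table of local weights in $\F_2$. The Main Theorem (\ref{main}) says that for every triangulation $K$, within the valence bound, of a $4$-manifold $X$ with boundary $-Y$, the partition function is
$$
Z_c(K)=\begin{cases} F_X(c) & \text{if } H^1(X;\F_2)=0,\\ 0&\text{otherwise.}\end{cases}
$$
Here $F_X$ is the Ozsv\'ath--Szab\'o cobordism map. Thus this invariant is the parity of the number of colorings of $K$ that obey a fixed list of local rules. For suitable $c$ the parity differs on two homeomorphic simply connected manifolds (Corollary~\ref{exotic}).

A weight in our sum depends on a ball of fixed radius, and not only on one simplex. Theorem~\ref{nogo} shows that the traditional form is too restrictive. If a single table of weights on simplices defines an invariant for all triangulations, then that invariant depends only on the stable diffeomorphism type. This holds over any field, and no field theory or local Pachner identity is assumed.

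The construction has limits. It uses the boundary, and we do not obtain the mixed invariants of closed manifolds. The valence bound is arbitrary, but the table depends on it. The entries of the table are finitely many counts of holomorphic triangles, which we do not tabulate.

Let us describe the method and its sources. Heegaard Floer maps are known to be algorithmically computable \cite{SW,LMW,MOT}, but the algorithms operate on a whole diagram. Our task is to make every step local. The triangulation gives a central surface, namely the regular embedding surface of gem theory (see \cite{CC} and compare \cite{BHRT}), and a multisection in the sense of \cite{IN}. We pass once around it, changing a bounded set of curves for each vertex. Zemke's graph cobordism maps \cite{Z1,Z2,Z3} express $F_X$ as the resulting product of triangle maps; compare \cite{Ol} for trisections. We run the algorithm of Sarkar and Wang \cite{SW} in boundedly many parallel rounds. An index estimate then shows that each triangle map changes only boundedly many coordinates. One global choice remains, a spanning tree, and we remove it by a parity argument related to the ``cut and count'' method of \cite{Cy}.

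The paper is arranged as follows. Section~\ref{review} defines state sums and recalls the Floer theory that we use. Section~\ref{diagrams} associates Heegaard diagrams to a triangulation. Section~\ref{nice} makes them nice by a local rule, and Section~\ref{triangles} proves that the triangle maps are local. The partition function is defined in Section~\ref{weights} and evaluated in Section~\ref{invariance}. Section~\ref{pairs} treats exotic pairs and weights on single simplices.

\section{State sums and Floer homology}\label{review}

In this section we fix the meaning of ``state sum'' and list the results that we quote. We pass freely between PL and smooth $4$-manifolds, and write $\F=\F_2$.

\begin{sect}{\bf Finite state sums.}
Fix a closed connected oriented $3$-manifold $Y$, a triangulation $T$ of $Y$, and an integer $D$. A \emph{lattice} is a PL triangulation $K$ of a compact connected oriented $4$-manifold $X$, with a simplicial identification $\partial K=-T$ and a total order on its vertex set $V$, such that each vertex lies in at most $D$ simplices. Every $X$ with boundary $-Y$ has a lattice if $D$ is large enough.
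\end{sect}

\begin{subsect}{\bf Definition.}\label{defsum}
A \emph{finite state sum} consists of a finite set $L$, an integer $r$, and a weight function $B$. For a state $S:V\to L$, the weight $B(v,S)\in\F$ depends only on the isomorphism type of the labeled ball of radius $r$ about $v$. This type records the center, the orientation, the relative order of the vertices, and the names of the vertices that belong to $T$. The \emph{partition function} is
$$Z(K)=\sum_{S:V\to L}\ \prod_{v\in V}B(v,S).$$
There are finitely many types of labeled balls, so $B$ is a finite table.
\end{subsect}

\begin{subsect}{\bf Conventions.}
\emph{Bounded} means bounded in terms of $D$ and $T$ only. An object near $v$ is chosen by a \emph{local rule} if it is determined by the ordered ball of some bounded radius about $v$. Such balls have finitely many types and no nontrivial automorphisms. Hence any choice that can be made inside a bounded picture can be made by a local rule: we make it once for each type. A bounded number of successive local rules is again a local rule.
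\end{subsect}

\begin{sect}{\bf Heegaard Floer homology.}
All Floer groups are hat versions over $\F$, and all groups and maps are summed over spin$^c$ structures \cite{OS1,OS2}.

Let $\Sigma$ be a closed oriented surface with a finite set $\w$ of basepoints. A \emph{system} is a set of disjoint simple closed curves in $\Sigma\setminus\w$ whose complementary components are planar and contain exactly one basepoint each. We call these the \emph{components of the system}. A system determines a handlebody, and a pair of systems determines a $3$-manifold with basepoints. The complex $\CF(\alpha,\beta)$ is generated by the sets of crossings that contain one point on each curve. A \emph{region} is a component of the complement of all the curves under consideration. A \emph{domain} is an integral combination of regions, and for us it always has multiplicity zero at $\w$.

A \emph{translate} of a curve is a small perturbation that crosses it in two points. These are denoted $\theta^+$ and $\theta^-$, with $\theta^+$ in the higher degree. Counting triangles gives an associative product
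$$\HF(\alpha,\beta)\otimes\HF(\beta,\gamma)\to\HF(\alpha,\gamma),$$
compatible with isotopies and handleslides in $\Sigma\setminus\w$. If a pair represents a connected sum of copies of $S^1\times S^2$, possibly none, its homology has a unique nonzero element of highest degree, the \emph{top class}. For a system and its translate, multiplication by the top class is the canonical identification.

Zemke associates a map to each cobordism containing a graph that meets the boundary in the basepoints. The ends may be disconnected or empty. We use the following properties \cite{Z1,Z2,Z3}.
\begin{itemize}
\item[(F1)] The maps respect composition and disjoint union. For a path between connected ends they are the maps of \cite{OS1}. Attaching to the graph an edge whose other end is free does not change the map. A $4$-ball containing an arc with one free end induces the identification $\HF(S^3)=\F$.

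\item[(F2)] The product is the map of the usual three-ended cobordism, made from $\Sigma\times(\text{triangle})$ and three thickened handlebodies, with a tripod in $\{w\}\times(\text{triangle})$ for each $w\in\w$ \cite[Section~9]{Z2}.

\item[(F3)] Suppose that two systems have a curve in common, up to translation. Surgery on $\Sigma$ along it gives a diagram from which the original $3$-manifold is recovered by a $1$-handle. The $1$-handle map is $x\mapsto x\times\theta^+$, and the $3$-handle map takes the coefficient of $\theta^-$. These formulas hold for stretched almost complex structures, and for all structures if the regions on both sides of the pair of curves contain basepoints. The $1$-handle maps commute with one another and with moves of the remaining curves. They commute with products if the curve belongs to all three systems.

\item[(F4)] Let $\lambda\subset\Sigma$ be a path between two basepoints. The product cobordism with graph $(\w\times[0,1])\cup(\lambda\times\{1/2\})$ induces the relative homology map $A_\lambda$. This map counts the disks in the differential, weighted by the intersection number of their $\alpha$-boundary with $\lambda$.
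\end{itemize}
In particular, a $4$-dimensional $1$-handlebody gives the top class if each basepoint is continued by an arc with a free end.

If $\partial X=-Y$, we write $F_X:\HF(Y)\to\F$ for the map of $X$ with an arc that starts at the basepoint and has a free end. It is the Ozsv\'ath--Szab\'o map of $X$ minus a ball, and it depends only on the diffeomorphism type of $X$ relative to $Y$.
\end{sect}

\section{Triangulations and Heegaard diagrams}\label{diagrams}

In this section we write $F_X$ as a product with one factor for each vertex of a barycentric subdivision.

\begin{sect}{\bf Projection to a pentagon.}
Let $K$ be a lattice. Attach the cone on $T$, with apex $*$, and let $K'$ be the barycentric subdivision of the result. Color each vertex of $K'$ by the dimension of the corresponding simplex, regarded as an element of $\Z/5$. The link of $*$ is $Y$, and all other links are spheres. Summing the barycentric coordinates of each color gives a map $(x_0,\dots,x_4):|K'|\to\Delta^4$. Put
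$$f=\sum_j x_j\zeta^j:|K'|\to\mathbb{C},\qquad \zeta=e^{2\pi\sqrt{-1}/5}.$$
Let $\Sigma=f^{-1}(0)$. Let $H_i$ be the preimage of the closed ray of argument $(2i-1)\pi/5$, and let $X_i$ be the preimage of the closed sector between the arguments $(2i\pm1)\pi/5$. Thus $\partial X_i=H_i\cup_\Sigma H_{i+1}$.

The images of the edges miss $0$. The rays miss the images of the vertices and are transverse to the images of the edges. Hence $\Sigma$ is a closed surface with a product neighborhood, and each $H_i$ is bicollared. The surface meets every $4$-simplex in a pentagon and meets every tetrahedron, so it is connected.

If $x_i=x_{i+1}=0$, then $f$ lies in the triangle with vertices $\zeta^{i+2},\zeta^{i+3},\zeta^{i+4}$, which misses the $i$th sector. The same argument applies if $x_i=x_{i-1}=0$. We can therefore fix a small $\varepsilon>0$ such that
\begin{equation}\label{eps}
x_{i-1}>\varepsilon\ \text{ and }\ x_{i+1}>\varepsilon\qquad\text{on } X_i\cap\{x_i\le\varepsilon\}.
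\end{equation}
Put $C_i=\Sigma\cap\{x_i=\varepsilon\}$. By (\ref{eps}), $C_i$ is disjoint from $C_{i\pm1}$.
\end{sect}

\begin{subsect}{\bf Lemma.}\label{pieces}
{\it
\begin{enumerate}
\item[(1)] The set $X_i\cap\{x_i\ge\varepsilon\}$ has one component $B_v$ for each vertex $v$ of color $i$, and $B_v$ is a cone on the link of $v$. The space $X_i$ is obtained from the $B_v$ and some $4$-balls by gluing along $3$-balls, whose boundaries meet $\Sigma$ in the curves of $C_i$.
\item[(2)] The curves of $C_{i-1}\cup C_i$ bound disjoint disks that cut $H_i$ into $3$-balls.
\end{enumerate}
All these pieces have bounded diameter.}
\end{subsect}

\noindent{\it Proof.} Consider the following sets, where $j\in\{i-1,i\}$, and the indicated sets $J$ of colors.
$$
\begin{array}{|l|l||l|l|}\hline
\text{set}&J&\text{set}&J\\ \hline
X_i\cap\{x_i\ge\varepsilon\}&i&H_i\cap\{x_{i-1},x_i\ge\varepsilon\}&i-1,\ i\\
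X_i\cap\{x_i\le\varepsilon\}&i-1,\ i+1&H_i\cap\{x_j\le\varepsilon\}&j-1,\ j+1\\
X_i\cap\{x_i=\varepsilon\}&i-1,\ i,\ i+1&H_i\cap\{x_j=\varepsilon\}&j-1,\ j,\ j+1\\ \hline
\end{array}
$$
Each set is the preimage of a convex polytope $P\subset\Delta^4$. By (\ref{eps}), the coordinates indexed by $J$ are positive on $P$. The polytope also contains a point $p$ of the open face with colors $J$ such that its defining equations are transverse to that face, and its additional inequalities are strict at $p$. For example, in the second row $p$ lies on a diagonal of the pentagon.

It follows that the preimage has one component for each simplex $\sigma$ with colors $J$. By convexity this component is a cone whose apex is the point of $\sigma$ over $p$, and it lies in the star of $\sigma$. The link of the apex is the link of $\sigma$, suspended once in the last two entries of the left half of the table. So the left half consists of the cones $B_v$, of $4$-balls, and of $3$-balls. The right half consists of $3$-balls, $3$-balls, and disks. The boundary of a $3$-ball in the last row is the union of one disk in $H_i$ and one in $H_{i+1}$. $\Box$

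\begin{sect}{\bf One move for each vertex.}
Put $\Sigma_v=\Sigma\cap B_v$. By a local rule, place one basepoint in each component of $\Sigma\setminus\bigcup_jC_j$. The basepoints in $\Sigma_*$ are fixed in terms of $T$, and one of them, $w_0$, serves as the basepoint of $Y$. The order on $V$ induces lexicographic orders on the vertices and simplices of $K'$, and hence on the basepoints. Nearby objects can be compared by a local rule.

List the vertices of $K'$ as $v_1=*,v_2,\dots,v_m$, first by color and then in order. If $v_t$ has color $i$, consider the following curves:
\begin{itemize}
\item the curves of $C_i$;
\item the curves of $C_{i+1}\cap\Sigma_{v_s}$, for $v_s$ of color $i$ with $s\le t$;
\item the curves of $C_{i-1}\cap\Sigma_{v_s}$, for $v_s$ of color $i$ with $s>t$.
\end{itemize}
They are disjoint, and by Lemma~\ref{pieces} their complementary components are planar and bounded. In each component, draw a small circle about every basepoint except the first. The result is a system $\delta_t$. Put $\delta_0=\delta_m$; this system comes from $C_4\cup C_0$. Then $\delta_{t-1}$ and $\delta_t$ differ only in $\Sigma_{v_t}$, and the moves of color $i$ lead from a system for $H_i$ to one for $H_{i+1}$. Choose by a local rule a translate $\alpha$ of $\delta_0$ that is transverse to all these curves.

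Surgery along $C_i$ turns $(\delta_{t-1},\delta_t)$ into a diagram for the link of $v_t$, together with diagrams whose two systems agree. For $t\ge2$ the pair therefore represents a connected sum of copies of $S^1\times S^2$. Let $\theta_t\in\HF(\delta_{t-1},\delta_t)$ be its top class.

Now fix $c\in\HF(Y,w_0)$. Let $c'\in\HF(Y,\w\cap\Sigma_*)$ be its image under the product cobordism in which each new basepoint begins at a free end. Define $\theta_1\in\HF(\alpha,\delta_1)$ by taking the tensor product of $c'$ with the top classes of the other surgered diagrams, and applying the $1$-handle maps along $C_0$.

The complex $\CF(\alpha,\delta_m)$ has zero differential, and it has one tensor factor $\langle\theta^+,\theta^-\rangle$ for each curve $a\in\alpha$. Let $\kappa$ be the linear form that takes the coefficient of $\theta^-\otimes\dots\otimes\theta^-$. The boundaries of the two bigons between $a$ and its translate together cover $a$ once. Hence
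\begin{equation}\label{action}
A_\lambda=\sum_{a\in\alpha}(\lambda\cdot a)\,\partial_a,
\end{equation}
where $\partial_a$ acts on the factor of $a$ by $\theta^+\mapsto\theta^-\mapsto0$.
\end{sect}

\begin{subsect}{\bf Proposition.}\label{formula}
{\it Let $\Lambda$ be a set of paths in $\Sigma$ which, as an abstract graph, is a tree with vertex set $\w$. For the appropriate orientation of $\Sigma$, which is determined locally by that of $X$,
$$F_X(c)=\kappa\Big(\prod_{\lambda\in\Lambda}A_\lambda\,(\theta_1\theta_2\cdots\theta_m)\Big).$$}
\end{subsect}

\noindent{\it Proof.} Let $\Theta_i$ be the product of the $\theta_t$ for which $v_t$ has color $i$. All the systems involved contain $C_i$, so by (F3) we may compute this product after surgery along $C_i$. On the closed surface that comes from $\Sigma_v$, every factor but one is the identity. The remaining factor is the top class, or $c'$ if $v=*$.

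By Lemma~\ref{pieces}(1) and (F3), it follows that $\Theta_i$ is the class given by $X_i$, with each basepoint continued by an arc with a free end. For $i=0$ there is one change. We delete an open cone neighborhood of $*$, continue $w_0$ to the new boundary $Y$, and evaluate on $c$.

By associativity, $\theta_1\cdots\theta_m=\Theta_0\Theta_1\Theta_2\Theta_3\Theta_4$. By (F2), these four multiplications form the map of the manifold made from $\Sigma\times(\text{hexagon})$ and thickenings of $H_0,H_1,\dots,H_4,H_0$. Five of its six boundary components are filled with the $X_i$. By (F1) and (F3), $\kappa$ is the map of a copy of $H_0\times[0,1]$ that fills the sixth. The union is $X$.

Before the maps $A_\lambda$ are inserted, the graph consists of one tree for each basepoint. By (F4), these maps join the trees according to $\Lambda$. The result is a single tree that meets $Y$ only in $w_0$. By (F1) it can be pruned to an arc with a free end. $\Box$

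\section{Nice diagrams and local moves}\label{nice}

In this section we simplify all the pairs $(\alpha,\delta_t)$ by one local rule.

\begin{sect}{\bf Nice pairs.}
A region of a pair $(\alpha,\beta)$ is a \emph{root} if it contains a basepoint. A disk region with $2n$ sides has \emph{degree} $n$. A region other than a root is \emph{bad} unless it is a bigon or a rectangle. The pair is \emph{nice} if it has no bad region.
\end{sect}

\begin{subsect}{\bf Lemma.}\label{niceprop}
{\it In a nice pair, each side of each $\beta$-curve borders a root. The pair is admissible, and the map for a change of almost complex structure is the identity on generators.}
\end{subsect}

\noindent{\it Proof.} A component of $\beta$ consists of one root and some bigons and rectangles, glued along $\alpha$-edges. Since it is connected, it is the root together with chains of rectangles, each of which starts at the root and ends at the root or in a bigon. Every boundary circle therefore meets the root.

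The jump of a nonnegative periodic domain across a $\beta$-curve is constant along the curve. By the first assertion it is both $\ge0$ and $\le0$. So the domain is constant on each component of $\alpha$, and hence zero. This is admissibility.

The index of a domain from $x$ to $y$ is $e+n_x+n_y$, where $e$ is the Euler measure and $n_x,n_y$ are the point measures \cite{L}. A nonzero nonnegative domain has $e\ge0$ and $n_x>0$. The continuation map counts domains of index zero, so only the constant ones contribute. $\Box$

\begin{sect}{\bf A parallel form of the Sarkar--Wang algorithm.}
The two moves in the next proof, and the reason that they terminate, are those of \cite{SW}. We repeat them because we need to know where they act.
\end{sect}

\begin{subsect}{\bf Lemma.}\label{localnice}
{\it There is a local rule that changes each $\delta_t$, by isotopies and handleslides in $\Sigma\setminus\w$, into a system $\beta_t$ with bounded components such that $(\alpha,\beta_t)$ is nice. Near a given point, $\beta_t$ depends on $t$ only through the part of $\delta_t$ in a bounded neighborhood. It agrees with $\delta_t$ there if that neighborhood meets no bad region.}
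\end{subsect}

\noindent{\it Proof.} Write $\beta$ for the system as it changes.

{\it Step 1.} A region $R$ other than a root is planar. It has both $\alpha$-edges and $\beta$-edges, for otherwise it would be a whole component of one system. If $R$ is not a disk, it has an $\alpha$-edge and a $\beta$-edge on different boundary circles. Push a finger from the $\beta$-edge through $R$ and just across the $\alpha$-edge. This lowers the number of boundary circles of $R$, creates a bigon, and preserves the topology of the other regions. Repeat until $R$ is a disk. We treat all regions at once, reserving different halves of each edge for its two sides.

{\it Step 2.} Define the \emph{height} of a region to be the least number of $\beta$-edges crossed by a path from it to a basepoint in the complement of $\alpha$. The heights are bounded, say by $d_0$. They are not recomputed later. A region $R$ of positive height has a $\beta$-side $e_R$ facing a region of smaller height, which we call its \emph{parent}.

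At first all regions are \emph{marked}. We perform rounds $d=d_0,\dots,1$. At the start of round $d$ the following will hold.
\begin{itemize}
\item Unmarked regions are bigons or rectangles.
\item Marked regions have height at most $d$.
\item A marked region other than a root is a disk and has a marked parent.
\end{itemize}
During the round we unmark every bigon or rectangle of height $d$. The remaining marked regions of height $d$ are \emph{active}. The \emph{excess} of an active region of degree $n$ is $n-2$.

In a component $Q$ of $\beta$, take an active region $R$ of least degree $n\ge3$. Number its $\alpha$-sides $a_1,\dots,a_n$ in cyclic order, with $e_R$ between $a_n$ and $a_1$. From each $a_k$, follow the corridor of unmarked rectangles glued along $\alpha$-edges until it reaches a marked region or a bigon. The corridor may have length zero.

Suppose first that for some $1<k<n$ the corridor ends in a region $R'\ne R$. Push a finger from $e_R$ through $a_k$ and along the corridor into $R'$. Then $R$ splits into regions of degrees $k$ and $n-k+1$, which inherit its height and parent. The parent and $R'$ each gain an $\alpha$-side. All other new regions are bigons or rectangles, and we leave them unmarked. If $R'$ is not active, the total excess in $Q$ drops by one. If $R'$ is active, the total is unchanged. In that case the decreasing list of degrees of active regions increases lexicographically, because $n$ was least.

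Otherwise the corridors from $a_2,\dots,a_{n-1}$ all return to $R$. Since $Q$ is planar, the pairs of sides joined by corridors do not interleave. An innermost pair is therefore of the form $a_k,a_{k+1}$ with $1\le k<n$. The $\beta$-side between them and one wall of their corridor form a whole side of a $\beta$-curve $b$. This side borders $R$ once, away from $e_R$, and otherwise borders only unmarked regions. Since $e_R$ separates $R$ from a marked region, $e_R$ does not lie on $b$. Slide the curve containing $e_R$ over $b$, along an arc in $R$ that starts on $e_R$. Then $R$ is replaced by regions of degrees $k$ and $n-k$, which inherit its height and parent. The parent gains two $\alpha$-sides, and the other new regions are unmarked rectangles. The total excess drops.

Thus finitely many moves remove all active regions from $Q$. They preserve the three conditions, because no region of height $d$ is the parent of a marked region.

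{\it Step 3.} The moves for $Q$ are determined by its active regions, their sides $e_R$, and the corridors that leave them. A move for another component can affect $Q$ only by attaching thin pieces along a $\beta$-side of a marked region of height less than $d$. It changes none of these data. It does not change the curve $b$ of a handleslide for $Q$ either, since the relevant side of $b$ borders no such region. So in each round we may treat all components at once, each by a choice that depends only on its own picture.

At the start of a round there are finitely many such pictures, so the new components are again bounded. There are boundedly many rounds. At the end only the roots are marked, and the pair is nice. No move is made in a component without bad regions, which proves the last assertion. $\Box$

\medskip
Consequently $\beta_{t-1}$ and $\beta_t$ have the same curves outside a bounded neighborhood of $v_t$. Moreover $\beta_m=\delta_0$, and $\beta_1$ agrees with $\delta_0$ outside a bounded neighborhood of $*$. From now on we regard $\theta_1$ as a class in $\HF(\alpha,\beta_1)$, and $\theta_t$, for $t\ge2$, as the top class of $\HF(\beta_{t-1},\beta_t)$.

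\section{Triangles and local operators}\label{triangles}

A generator has one point on each $\alpha$-curve. So $\CF(\alpha,\beta_t)$ is a subspace of
$$E_t=\bigotimes_{a\in\alpha}\F[a\cap\beta_t],$$
and each factor has bounded dimension. In this section we show that multiplication by $\theta_t$ involves boundedly many factors.

\begin{sect}{\bf Preparing the triple.}
Fix $t\ge2$ and write $\beta=\beta_{t-1}$ and $\gamma=\beta_t$. Call a component of $\beta$, and its basepoint, \emph{disturbed} if its closure meets a curve that belongs to only one of the two systems. An undisturbed component is also a component of $\gamma$. Call a shared curve \emph{remote} if the components on both of its sides are undisturbed. All other curves of $\beta$ and $\gamma$ are \emph{nearby}. The disturbed components and the nearby curves lie within bounded distance of $v_t$.

In $\gamma$, replace each shared curve by a translate. By Lemma~\ref{niceprop}, we can put one crossing next to the root on the left of the curve and the other next to the root on its right.

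For each disturbed basepoint $w$, choose a very small disk about $w$. From each boundary circle of the component of $\beta$ containing $w$, push a finger up to this disk, inside the root of $(\alpha,\beta)$. Do the same for $\gamma$, inside the root of $(\alpha,\gamma)$. Fingers of $\beta$ may cross those of $\gamma$. Finally put the curves in general position. These changes are local, and they do not alter the combinatorics of $(\alpha,\beta)$ or $(\alpha,\gamma)$. The triple now has the following property.
\begin{itemize}
\item[$(\dagger)$] Each side of each curve of $\beta$ and of $\gamma$ borders a region of the triple that contains a basepoint.
\end{itemize}
As in Lemma~\ref{niceprop}, $(\dagger)$ excludes nonzero nonnegative periodic domains. So the triple and the pair $(\beta,\gamma)$ are admissible.

A domain of $(\beta,\gamma)$ vanishes on the undisturbed components, apart from the thin strips between translates. Hence $\CF(\beta,\gamma)$ is the tensor product of a complex $C_{\rm near}$, defined by the nearby curves, and one factor $\langle\theta^+,\theta^-\rangle$ with zero differential for each remote curve. The complex $C_{\rm near}$ and its relative grading depend only on a bounded part of the diagram and the almost complex structure there. Thus $\theta_t$ is represented by a cycle
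\begin{equation}\label{cycle}
\theta_{\rm near}\otimes\theta^+\otimes\dots\otimes\theta^+,
\end{equation}
where $\theta_{\rm near}$ represents the top class of $C_{\rm near}$.

We count embedded holomorphic curves in $\Sigma\times(\text{triangle})$, as in \cite[Section~10]{L}. We use almost complex structures that are split outside small disjoint disks about the crossings. Every component of a holomorphic curve passes through these disks, so the usual transversality argument applies to generic structures of this kind. Each connected component has its own nonnegative domain. By positivity of intersections, its projection to $\Sigma$ lies in the support of that domain together with the adjacent disks.

Let $b$ be remote and $x\in b\cap\alpha$. The \emph{small triangle} at $x$ is the part of the thin strip along $b$ that runs from $\theta^+$ to $x$ and to the nearest point of $\alpha\cap\gamma$. It contributes $1$ to the count.
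\end{sect}

\begin{subsect}{\bf Lemma.}\label{estimate}
{\it Consider a connected holomorphic curve of index zero that avoids $\w$ and whose $(\beta,\gamma)$-corners on remote curves are at the points $\theta^+$. Either it is a small triangle, or its projection lies within bounded distance of $v_t$.}
\end{subsect}

\noindent{\it Proof.} Let $S$ be its source, $k$ its degree over the triangle, and $\mathcal D$ its domain. The index formula of \cite{L} gives
\begin{equation}\label{index}
0=\frac k2-\chi(S)+2e(\mathcal D).
\end{equation}

{\it The multiplicities are bounded.} The part of $\partial\mathcal D$ on a curve of $\beta$ or $\gamma$ is zero or the image of one arc. So the jump of $\mathcal D$ across that curve takes at most two values, and they are consecutive. By $(\dagger)$ it takes a value $\ge0$ and a value $\le0$. All these jumps therefore lie in $\{-1,0,1\}$. Any region is joined to a basepoint by a path that avoids $\alpha$ and crosses boundedly many edges. Hence the multiplicities of $\mathcal D$ are bounded.

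{\it The degree is bounded.} At a crossing of a remote curve with its translate, two quadrants are thin and two are wide. Define $e'$ by adding $1/4$ to the Euler measure of a region for each such wide corner, and subtracting $1/4$ for each thin one. At a crossing that is not a corner of $S$, the thin and the wide multiplicities of $\mathcal D$ have the same sum. At a corner $\theta^+$ of $S$, the thin sum is larger by one, as it is for a small triangle. If $k'$ of the $k$ corners of type $(\beta,\gamma)$ are remote, then $e(\mathcal D)=e'(\mathcal D)+k'/4$. So (\ref{index}) becomes
\begin{equation}\label{index2}
\frac{k+k'}2+2e'(\mathcal D)=\chi(S)\le1.
\end{equation}

Let $U_0$ be the union of the closed regions that meet a nearby curve or a disturbed component. This is a bounded set near $v_t$. A region outside $U_0$ without a basepoint is of one of two kinds. If it is thin, then $e'=0$. Otherwise it corresponds to a rectangle or a bigon of the nice pair $(\alpha,\beta)$, and $e'$ is $0$ or $1/2$. Since the multiplicities are bounded, $e'(\mathcal D)$ is bounded below. Also $k-k'$ is at most the number of nearby curves. By (\ref{index2}), $k$ is bounded.

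{\it The projection is bounded.} A point in the support of $\mathcal D$ is joined to a basepoint by a bounded path. The multiplicity drops to zero along this path, so the path crosses one of the $3k$ curves that contain the boundary of $S$. Each of these curves is bounded, and $S$ is connected. So the projection has bounded diameter. This proves the lemma if the support of $\mathcal D$ contains a region of $U_0$.

{\it The remaining curves are small.} Otherwise $k'=k$ and $e'(\mathcal D)\ge0$. Then (\ref{index2}) forces $k=1$, $\chi(S)=1$, and $e'(\mathcal D)=0$. Thus $S$ is a triangle with boundary on some $a\in\alpha$, a remote curve $b$, and its translate. Collapse the translates onto their curves. We obtain a map of a disk with boundary on $a$ and $b$, with corners $x$ and $y$, whose domain $\overline{\mathcal D}$ is nonnegative and has Euler measure zero.

The Maslov index of this disk is $2e(\overline{\mathcal D})=0$. By the trace formula of \cite{DRS} it also equals $(m_x+m_y)/2$, where $m_x$ is the sum of the four multiplicities at $x$. So $\overline{\mathcal D}$ vanishes near $x$ and $y$. It follows that $x=y$, that $\overline{\mathcal D}$ has no jump across $a$ or $b$, and hence that $\overline{\mathcal D}=0$. Thus $\mathcal D$ lies in the thin strip along $b$. It differs from the small triangle by a multiple of the difference of the two thin bigons, and nonnegativity forces this multiple to be zero. $\Box$

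\begin{sect}{\bf The operators.}
We now turn the estimate into a finite collection of matrices.
\end{sect}

\begin{subsect}{\bf Proposition.}\label{gates}
{\it For $2\le t\le m$, a local rule chooses a bounded set $I_t$ of $\alpha$-curves near $v_t$ and a linear map
$$G_t:\bigotimes_{a\in I_t}\F[a\cap\beta_{t-1}]\to\bigotimes_{a\in I_t}\F[a\cap\beta_t]$$
with the following properties. For $a\notin I_t$ we have $a\cap\beta_{t-1}=a\cap\beta_t$. The map $G_t\otimes{\rm id}:E_{t-1}\to E_t$ restricts to a chain map $\CF(\alpha,\beta_{t-1})\to\CF(\alpha,\beta_t)$ that induces multiplication by $\theta_t$.}
\end{subsect}

\noindent{\it Proof.} Consider a holomorphic curve counted in the product with (\ref{cycle}). By regularity each of its components has index $\ge0$. The total index is zero, so each component has index zero. By Lemma~\ref{estimate}, the components that are not small triangles project into a bounded neighborhood $U$ of $v_t$.

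Let $N$ consist of the nearby curves, together with the remote pairs whose thin strips or crossing disks meet $U$. Let $I_t$ be the set of $\alpha$-curves that meet a curve of $N$. For a pair outside $N$, the component with a corner at its point $\theta^+$ is a small triangle, disjoint from all other components. There is exactly one small triangle at each point of $\alpha$ on that pair. Conversely, these small triangles can be added to any embedded curve whose $\beta$- and $\gamma$-boundary is on $N$ and whose components have index zero. By Lemma~\ref{estimate}, the result is embedded.

The triangle map therefore leaves unchanged the coordinates that are not on $N$. It changes those on $N$ by a matrix that does not depend on the other coordinates, and it preserves the set of $\alpha$-curves that they occupy. This defines $G_t$ on tuples that have exactly one point on each $\beta$-curve of $N$. We let $G_t$ be zero on other tuples.

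The matrix depends only on $\theta_{\rm near}$ and on the diagram and almost complex structure over a bounded set. For each of the finitely many pictures, choose these data once, in some lattice where the picture occurs. In any other lattice where it occurs, extend the almost complex structure and perturb it slightly to make it regular. This does not change the finitely many regular counts that define $G_t$ and $C_{\rm near}$. So (\ref{cycle}) still represents the top class, and the same matrix computes the product. By Lemma~\ref{niceprop}, we may use unrelated almost complex structures for different $t$. $\Box$

\begin{subsect}{\bf Lemma.}\label{initial}
{\it The class $\theta_1$ is represented by a cycle $\xi\otimes\theta^+\otimes\dots\otimes\theta^+\in E_1$, where $\xi$ involves a bounded set $I_1$ of $\alpha$-curves near $*$ and is determined by $c$ and a local rule.}
\end{subsect}

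\noindent{\it Proof.} By (F3), $\theta_1\in\HF(\alpha,\delta_1)$ is obtained from $c'$ by $0$-handles and by $1$-handles along all the curves of $\delta_0$ outside the interior of $\Sigma_*$. The moves from $\delta_1$ to $\beta_1$ take place in a bounded neighborhood of $*$, which we take to contain $\Sigma_*$. Call a curve of $\delta_0$ distant if the components on both of its sides miss this neighborhood.

By (F3) we may attach the $1$-handles for the other curves first, then perform the moves, and attach the $1$-handles for the distant curves last. Before the last step we have a bounded nice diagram, together with spheres that each contain one basepoint and no curves. The class in the bounded diagram depends only on $c$ and the picture near $*$. Let $\xi$ be a cycle representing it. The last step adds a factor $\theta^+$ for each distant curve. $\Box$

\section{States, weights, and the partition function}\label{weights}

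\begin{sect}{\bf States.}
Fix a vertex $\rho$ of $T$. A state has three parts. The first two select a tree, and the third records the passage through the operators.
\end{sect}

\begin{subsect}{\bf Definition (labels of vertices and edges).}\label{treelabels}
Give each vertex of $K$ a label $h(v)\in\Z/3$ and each edge a label $z(uv)\in\F$. For an oriented edge $uv$, let $\eta(uv)\in\{-1,0,1\}$ be congruent to $h(v)-h(u)$. The labels are \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(a)] $h(\rho)=0$, and the integer cochain $\eta$ sums to zero around each triangle.
\item[(b)] Each vertex $v\ne\rho$ has a neighbor $u$ with $\eta(uv)=1$. The first such neighbor is denoted $v^-$.
\item[(c)] The cochain $z$ sums to zero around each triangle and vanishes on every edge $v^-v$.
\end{enumerate}
\end{subsect}

\begin{subsect}{\bf Definition (paths).}
By a local rule, assign each basepoint to a vertex of $K$ at bounded distance, in such a way that the basepoints in $\Sigma_v$ go to $v$ for every $v\in V$. Let $w_v$ be the first basepoint assigned to $v$. Choose a bounded path in $\Sigma$ from every other basepoint assigned to $v$ to the point $w_v$. For every edge $uv$, choose a bounded path from $w_u$ to $w_v$.

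If $h$ satisfies (a) and (b), let $\Lambda(h)$ consist of all paths of the first kind and the paths for the edges $v^-v$. We order them using the order on basepoints. By (\ref{action}), the operator $A_\lambda$ of each path acts only on the boundedly many $\alpha$-curves that the path crosses.
\end{subsect}

\begin{subsect}{\bf Definition (labels of curves).}
Consider the operators $G_2,\dots,G_m$, followed by the $A_\lambda$ for $\lambda\in\Lambda(h)$. Only boundedly many of them act on a given curve $a\in\alpha$, and their order can be read from a bounded ball. A \emph{history} of $a$ is a list of crossings on $a$. It begins with a point of $a\cap\beta_1$ and has one further entry for each operator that acts on $a$. The entry for $G_t$ lies in $a\cap\beta_t$, and the entry for $A_\lambda$ lies in $a\cap\beta_m$. So each operator has an input and an output on each curve on which it acts.

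A \emph{state} consists of $h$, $z$, and a history of each $\alpha$-curve.
\end{subsect}

\begin{sect}{\bf Weights.}
The weight of a state is the product of the following elements of $\F$.
\begin{enumerate}
\item For each vertex and triangle of $K$, the number $1$ if the conditions of \ref{treelabels} hold there, and $0$ otherwise.
\item The coefficient in $\xi$ of the tuple of first entries on the curves of $I_1$.
\item For each $a\notin I_1$, the number $1$ if its first entry is $\theta^+$, and $0$ otherwise.
\item For each operator, its matrix entry between its inputs and its outputs.
\item For each $a$, the number $1$ if its last entry is $\theta^-$, and $0$ otherwise.
\end{enumerate}
\end{sect}

\begin{sect}{\bf Partition function.}
Let $Z_c(K)$ be the sum of the weights of all states.
\end{sect}

\begin{subsect}{\bf Main Theorem.}\label{main}
{\it For every $T$, $D$, and $c\in\HF(Y)$, the function $Z_c$ is a finite state sum in the sense of Definition~\ref{defsum}. If $K$ is any lattice for $X$, then
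$$
Z_c(K)=\begin{cases} F_X(c) & \text{if } H^1(X;\F)=0,\\ 0&\text{otherwise.}\end{cases}
$$
In particular, $Z_c(K)$ does not depend on the triangulation, the order on its vertices, or $D$. It is an invariant of the smooth manifold $X$ relative to its boundary.}
\end{subsect}

We prove the theorem in the next section.

\section{Invariance of the partition function}\label{invariance}

\begin{sect}{\bf Finiteness and locality.}
Every label and every factor of the weight belongs to a bounded part of $K'$. Assign each of them to a nearby vertex of $K$ by a local rule. This is possible also in the cone on $T$, which is bounded. Each vertex receives boundedly many labels, each with boundedly many values. We encode them injectively in a fixed finite set $L$ and give weight zero to unused symbols.

By Proposition~\ref{gates}, Lemma~\ref{initial}, and (\ref{action}), each factor is determined by a labeled ball of bounded radius. Let $B(v,S)$ be the product of the factors assigned to $v$. This puts $Z_c$ in the form of Definition~\ref{defsum}.
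\end{sect}

\begin{sect}{\bf Evaluation of the sum.}
For $h$ satisfying (a) and (b), let $\mathcal Z(h)$ be the $\F$-vector space of cochains $z$ satisfying (c). The sum over histories is the expansion of a product of matrices, and it does not involve $z$. By Proposition~\ref{gates} and Lemma~\ref{initial},
\begin{equation}\label{sum}
Z_c(K)=\sum_h|\mathcal Z(h)|\cdot\kappa\Big(\prod_{\lambda\in\Lambda(h)}A_\lambda\,(\theta_1\theta_2\cdots\theta_m)\Big).
\end{equation}
In $\F$, the number $|\mathcal Z(h)|$ is $1$ if $\mathcal Z(h)=0$, and is $0$ otherwise.
\end{sect}

\begin{subsect}{\bf Lemma.}\label{tree}
{\it If $H^1(X;\F)\ne0$, then $\mathcal Z(h)\ne0$ for every $h$. If $H^1(X;\F)=0$, then exactly one $h$ satisfies {\rm(a)} and {\rm(b)}. For this $h$ the edges $v^-v$ form a spanning tree, and $\mathcal Z(h)=0$.}
\end{subsect}

\noindent{\it Proof.} Let $\Gamma$ be the graph with vertex set $V$ and edges $v^-v$. It has $|V|-1$ edges. If it is disconnected, the coboundary of the indicator function of one of its components is a nonzero element of $\mathcal Z(h)$. If it is connected, it is a spanning tree, and $\mathcal Z(h)\cong H^1(X;\F)$. This proves the first assertion.

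Suppose that $H^1(X;\F)=0$. Then $H^1(X;\Z)=0$, so $\eta$ is the coboundary of a function $g:V\to\Z$ with $g(\rho)=0$. Since $|\eta|\le1$, we have $g(v)\le{\rm dist}(v,\rho)$. The function $g$ drops by one at each step of the path $v,v^-,v^{--},\dots$, and this path can end only at $\rho$. Hence $g(v)\ge{\rm dist}(v,\rho)$. So $h$ is the distance from $\rho$ modulo $3$. Conversely, this $h$ satisfies (a) and (b), and its graph $\Gamma$ is connected. $\Box$

\medskip
If $H^1(X;\F)\ne0$, every term of (\ref{sum}) vanishes. Otherwise there is one term, its coefficient is $1$, and $\Lambda(h)$ is a tree with vertex set $\w$. By Proposition~\ref{formula} this term is $F_X(c)$. The Main Theorem is proved. $\Box$

\section{Exotic pairs}\label{pairs}

\begin{sect}{\bf A pair that the state sum distinguishes.}
Let $W$ be Akbulut's contractible manifold \cite{A}. It is given by a symmetric link of two unknots, one dotted and one $0$-framed. The symmetry induces an involution $\tau$ of $\partial W$, which extends to a homeomorphism of $W$ by Freedman's theorem. Write $W_\tau$ for $W$ with its boundary identification changed by $\tau$.

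Let $E$ be the cobordism obtained by attaching a $(-1)$-framed $2$-handle along the meridian of the dotted circle. Put $Q=W\cup E$ and $Q'=W_\tau\cup E$. These are homeomorphic simply connected manifolds. The manifold $Q$ is a Stein domain, since the meridian has Thurston--Bennequin number zero in the Stein diagram of $W$ \cite{AM}. In $Q'$ the new handle is attached along the meridian of the $0$-framed circle. Its core and the cocore of the $2$-handle of $W$ form a sphere of square $-1$.
\end{sect}

\begin{subsect}{\bf Corollary.}\label{exotic}
{\it For every triangulation of the boundary and every $D$, there is a finite state sum invariant that equals $1$ on all lattices for $Q$ and $0$ on all lattices for $Q'$. The second statement holds for every identification of the boundary of $Q'$. There is likewise a finite state sum invariant that equals $1$ on $W$ and $0$ on $W_\tau$.}
\end{subsect}

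\noindent{\it Proof.} Let $c\in\HF(-\partial Q)$ be the contact class of the Stein structure. The map of a Stein filling sends the contact class to the generator in the canonical spin$^c$ structure, and to zero in the others \cite{P,Gh}. Hence $F_Q(c)=1$.

The manifold $Q'$ is a blow-up. By the blow-up formula \cite{OS1}, only the spin$^c$ structures that evaluate to $\pm1$ on the exceptional sphere contribute to the hat map, and they contribute in equal pairs. Hence $F_{Q'}=0$. Now apply the Main Theorem.

For the last statement use the image of $c$ under the map of $E$. By the composition law, $F_W$ and $F_{W_\tau}$ send this class to $1$ and $0$. $\Box$

\medskip
After a connected sum with $S^2\times S^2$, both circles in the diagram of $W$ become $0$-framed and $\tau$ extends smoothly. So both pairs are stably diffeomorphic relative to the boundary.

\begin{sect}{\bf Weights on single simplices.}
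Let $k$ be any field. A \emph{simplicial state sum} labels the simplices of an ordered triangulation by elements of a finite set. The weight of a simplex is an element of $k$ that depends only on the labels of its faces, listed according to the vertex order. For a $4$-simplex it may also depend on the orientation sign. No bound is placed on the valence. If there is a boundary, each of its components is a copy of $T$ and contributes a fixed function of its labels. The sums of \cite{DW,CKY,DR} are of this kind.
\end{sect}

\begin{subsect}{\bf Theorem.}\label{nogo}
{\it Suppose that a simplicial state sum is independent of the ordered triangulation for all closed connected oriented $4$-manifolds. Then it takes equal values on stably diffeomorphic manifolds, and hence on manifolds related by an orientation-preserving homeomorphism.

Suppose instead that it is independent of the ordered triangulation for all connected oriented $4$-manifolds bounded by one or more copies of $T$. Then it takes equal values on such manifolds that are stably diffeomorphic relative to the boundary.}
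\end{subsect}

\noindent{\it Proof.} Let $M$ be one of the manifolds in question. Let $N$ be an unknotted solid torus in an interior ball, and let $M_n$ be the $n$-fold cyclic cover of $M$ branched along the torus $\partial N$, made by cutting along $N$. The pair $(S^4,\partial N)$ is the double of a standard annulus in $B^4$. The cover of $B^4$ branched along this annulus is a boundary connected sum of $n-1$ copies of $S^2\times D^2$ \cite{AK}. Therefore
\begin{equation}\label{cover}
M_n\cong(\#^nM)\ \#\ (\#^{n-1}S^2\times S^2).
\end{equation}

Triangulate $M$ so that $N$ and $\partial N$ are full subcomplexes. Lift the triangulation and its order to $M_n$, breaking ties arbitrarily. The lift has one copy of each simplex of $\partial N$ and $n$ copies of every other simplex.

Fix a labeling $a$ of $\partial N$, and let $w_a$ be the product of the weights of its simplices. Let $P_a$ be the matrix, indexed by the labelings of the simplices of $N$ not in $\partial N$, that is given by the state sum of $M$ cut along $N$. We include in it the weights of those simplices on one side of the cut. Then
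$$Z(M_n)=\sum_aw_a\,{\rm tr}(P_a^{\,n})=\sum_{\lambda\in\bar k^\times}m_\lambda\lambda^n\qquad\text{for all }n\ge1,$$
where only finitely many $m_\lambda\in\bar k$ are nonzero. By the Vandermonde determinant, the $m_\lambda$ are determined by the values for large $n$.

If $M$ and $M'$ are stably diffeomorphic, then (\ref{cover}) shows that $M_n\cong M'_n$ for all large $n$: replace the summands one at a time. So $M$ and $M'$ have the same coefficients $m_\lambda$. Taking $n=1$ gives $Z(M)=Z(M')$. Homeomorphic closed oriented $4$-manifolds are stably diffeomorphic by Gompf's theorem \cite{G}. $\Box$

\section{Concluding remarks}

We have shown that a Floer-theoretic invariant of smooth $4$-manifolds is a finite sum of products of local weights on a triangulation. In this sense the hope behind \cite{CF} and \cite{CKS} is realized for manifolds with boundary. We have also shown that no single table of weights on simplices can realize it for all triangulations.

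Several questions are left open. Does a finite state sum in the sense of Definition~\ref{defsum}, with empty boundary, distinguish a closed oriented exotic pair? Can the radius be made independent of the valence bound? Is there a version with integer weights? Our operators are indexed by vertices and act on curves that link the triangles. Do they come from a differential graded Hopf category?

\end{document}
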